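\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\ket}[1]{\vert #1\rangle}
\newcommand{\bra}[1]{\langle #1\vert}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{center}
{\LARGE\bf Brownian Motion of Droplets\\[4pt] in the XXZ Heisenberg Chain}\\[14pt]
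Claude. Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
We study the unitary evolution of the ferromagnetic spin-$\frac12$ XXZ chain
from a state in which a droplet of the down-magnetized phase lies inside the
up-magnetized phase. The anisotropy $\Delta>1$, the positive (or infinite)
temperature and the nonzero magnetization of the phases are arbitrary. We prove
that a droplet of length $n$ keeps its size and its sharp walls for a time
exponential in $n$, and that its position converges under diffusive scaling to a
Brownian motion. The diffusion constant is finite, strictly positive and
independent of $n$. On the infinite chain, a wall between the two phases performs
the same motion, and the mean magnetization solves the heat equation for a step
of any height. The proof extends the flat band of droplet states from the bottom
of the spectrum to states of positive energy density.

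\medskip
\noindent{\small{\bf Keywords:} XXZ chain, droplets, domain walls, Brownian
motion, Fick's law, Pitman transform.}

\noindent{\small{\bf MSC 2020 numbers:} 82C10, 82C24, 82C70, 60F05.}

\section{Introduction}

The droplet states of the ferromagnetic XXZ chain were constructed by
Nachtergaele and Starr \cite{NS}; see \cite{NSS,FS} for later developments. They
form a band whose width is exponentially small in the length of the droplet, so
that at zero temperature a large droplet hardly moves. In this paper we determine
how it moves at positive temperature, when it is surrounded and filled by an
interacting gas of excitations.

Let $\Delta=(q+q^{-1})/2$ with $0<q<1$. We write $S_x=S_x^3$ and
$M_I=\sum_{x\in I}S_x$. The interaction is
$$
h_x=\tfrac14-S_xS_{x+1}-\Delta^{-1}(S^1_xS^1_{x+1}+S^2_xS^2_{x+1}),
$$
and the spin current $j_x=i[h_x,S_{x+1}]$ satisfies
$\frac{d}{dt}S_x=j_{x-1}-j_x$. With $A=\frac12\sqrt{1-\Delta^{-2}}$ and
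$a,b\in\{0,+,-\}$, we use the Hamiltonians of \cite{NS},
\begin{equation}
H^{ab}_{[x,y]}=\sum_{z=x}^{y-1}h_z-A\,(aS_x+bS_y).
\end{equation}
These include the kink Hamiltonian $H^{+-}$, the antikink Hamiltonian $H^{-+}$
and the droplet Hamiltonian $H^{++}$. Fix $\beta\ge0$ and $\mu>0$, and let
$\rho^{ab}_I(\pm\mu)$ be the density matrix proportional to
$\exp(-\beta H^{ab}_I\pm\mu M_I)$. As $I\uparrow\Z$, these converge to two
stationary states which are exchanged by the spin flip. We call them the up and
down phases. The up phase is denoted by $\omega$, and $m=\omega(S_0)$. As $\mu$
varies, $m$ takes every value in $(0,\frac12)$.

There is a detailed physical picture of what happens when the two phases are
brought into contact. A magnon that meets the wall passes through it and
displaces it \cite{GHE}, and random arrivals of magnons should make the wall
diffuse \cite{GMVK}. Error-function profiles were found numerically in
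\cite{LZP}. Generalized hydrodynamics predicts a jump of the magnetization on the
ballistic scale \cite{PDC}, and gives formulae for spin diffusion and current
fluctuations \cite{GV,DBD,YKBI}. These derivations assume a hydrodynamic
description. Among the results that do not, the closest are the lower bounds on
the zero-field diffusion constant in \cite{Pro,MKP} and the exact current
fluctuations in the limit of strong anisotropy in \cite{IKFS}. Brownian motion has
been derived from Hamiltonian dynamics for classical particles colliding on a line
\cite{Spi}, and diffusion for a heavy quantum particle weakly coupled to free
phonons \cite{DK}. Here the medium is itself an interacting quantum system, and
there is no small parameter.

\subsection{Main Result}

Let $N$ be a large integer, $L=N^3$ and $\Lambda=[-L,L]$. The initial state has a
droplet on $[1,n]$:
\begin{equation}\label{initial}
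\rho_n=\rho^{+0}_{[-L,0]}(\mu)\otimes\rho^{00}_{[1,n]}(-\mu)
\otimes\rho^{0+}_{[n+1,L]}(\mu).
\end{equation}
It evolves with $H^{++}_\Lambda$, in which there is no bulk field. To locate the
droplet in a spin configuration, let $(X_-,X_+]$ be the interval $I\subset\Lambda$
on which $M_I$ is smallest, with ties broken by a fixed rule. Put
$\varepsilon_x=-1$ on this interval and $\varepsilon_x=1$ elsewhere. The $X_\pm$
are observables, and $X_\pm(t)$ denotes their Heisenberg evolution.

\begin{theorem}\label{main}
There are constants $C,C',D\in(0,\infty)$, depending only on $\Delta,\beta,\mu$,
for which the following hold as $N\to\infty$, uniformly in $C'\log N\le n\le L/2$.

a) Let all $S_x$ be measured at a time $t$ with $|t|\le L$. With probability
tending to one, uniformly in $t$, the outcome satisfies
$|X_+-X_--n|\le C\sqrt{n\log N}$ and
$$
\Big|\sum_{x\in I}(S_x-m\varepsilon_x)\Big|\le C\big(\sqrt{|I|\log N}+\log N\big)
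\quad\text{for every interval }I\subset\Lambda .
$$

b) Let $B$ be a Brownian motion with $\mathbb E B(T)^2=2DT$. For any
$T_1,\dots,T_k\ge0$ and any bounded continuous functions $f_1,\dots,f_k$,
$$
\Tr\Big[\rho_n\,f_1\Big(\frac{X_-(N^2T_1)}{N}\Big)\cdots
f_k\Big(\frac{X_-(N^2T_k)}{N}\Big)\Big]\longrightarrow
\mathbb E\prod_{i=1}^kf_i(B(T_i)).
$$
\end{theorem}

The times in b) need not be ordered or distinct. Hence the positions at different
times commute in the limit, and successive unsharp measurements of the position
have the statistics of $B$. By a), the two walls move together whenever
$n\log N=o(N^2)$. Since $N$ may be as large as $e^{n/C'}$, the droplet survives for
a time exponential in its length. Its diffusion constant does not depend on that
length, and is given by
\begin{equation}\label{Dformula}
D=\frac1{2m^2}\lim_{t\to\infty}\frac{\omega(Q_t^2)}{t},\qquad
Q_t=\int_0^t\alpha_s(j_0)\,ds .
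\end{equation}
Here $\alpha_t$ is the dynamics of the infinite chain. The existence of the limit
is part of the result.

On the infinite chain, let $\omega_{+-}$ be the limit of
$\rho^{00}_{[-L,0]}(\mu)\otimes\rho^{00}_{[1,L]}(-\mu)$.

\begin{theorem}\label{main2}
Let $f$ be real, continuous and compactly supported, and let $T>0$. In the state
$\omega_{+-}$, the observable $N^{-1}\sum_xf(x/N)\,\alpha_{N^2T}(S_x)$ converges in
distribution to
$$
m\int f(y)\operatorname{sgn}(B(T)-y)\,dy .
$$
In particular, the mean magnetization converges weakly to
$-m\operatorname{erf}(y/\sqrt{4DT})$, the solution of
$\partial_Tu=D\,\partial_y^2u$ with step initial data.
\end{theorem}

Thus Fick's law holds on average, although the wall is sharp in each measurement.
We do not treat $\mu=0$, and we do not evaluate $D$ by the Bethe ansatz.

The idea of the proof is to regard a configuration as a height function. In the up
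phase the height increases on average. Folding its graph at two marked levels
produces a droplet. We construct a quantum version of this folding which turns
$H^{--}_\Lambda$ into $H^{++}_\Lambda$, up to exponentially small errors, and under
which the marked levels are constants of the motion. Each wall then sits where the
height of the {\em pure} phase crosses a fixed level, so its displacement is about
$Q_t/m$. The same relation between position and current governs a tagged particle
on a line \cite{Spi}. At zero temperature the pure phase is
$\ket{\up\dots\up}$. Its $H^{--}$-energy is $A$, which is the droplet energy found
in \cite{NS}, and the marked levels label the flat band.

Section \ref{sec:Ham} recalls the properties of Gibbs states that we need, and
introduces a unitary operator which turns the kink Hamiltonian into the antikink
Hamiltonian. In Section \ref{sec:fold} two such operators are combined to fold the
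pure phase. Section \ref{sec:fluct} describes the fluctuations of the height in the
pure phase. In Section \ref{sec:ROP} we unfold the state \eqref{initial} and
complete the proof of Theorem \ref{main}, and Section \ref{sec:inf} treats the
infinite chain. Appendix A contains two facts used in Section \ref{sec:fluct}.
Appendix B proves that $D>0$.

\section{Properties of the XXZ Hamiltonians and their Gibbs states}\label{sec:Ham}

The letters $C$ and $c$ denote positive constants, independent of $N$ and $n$,
which may change from line to line. Let $\Alg_{\le y}$ and $\Alg_{\ge y}$ be the
algebras of the half-lines, and let $\tau_x$ be translation by $x$. An observable is
{\em rapidly localized} if, for every $\lambda$, it can be approximated in norm to
within $O(e^{-\lambda r})$ by observables supported in $[-r,r]$.

\begin{proposition}\label{Gibbs}
The following hold uniformly in the interval $I$ and the boundary fields.

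a) Let $H$ be $H^{ab}_I$, possibly with a multiple of $M_I$ added or a bond removed,
and let $z$ lie in a bounded subset of $\mathbb C$. If $O$ is rapidly localized and
$V$ is local, then $e^{zH}Oe^{-zH}$ and $e^{-z(H+V)}e^{zH}$ are rapidly localized.
They converge in norm as $I$ increases to $\Z$ or to a half-line.

b) If $I$ is divided into two intervals $I'$ and $I''$, then
$c\,\rho_{I'}\otimes\rho_{I''}\le\rho_I\le C\rho_{I'}\otimes\rho_{I''}$, for any
boundary fields on the three intervals. Likewise, changing the boundary fields
changes $\rho_I$ by at most a constant factor.

c) Changing the length or the boundary field at one end of $I$ changes the marginal
of $\rho_I$ on the sites at distance at least $r$ from that end by at most
$Ce^{-cr}$ in trace norm.

d) On $\Alg_{\le0}\otimes\Alg_{\ge r}$ one has
$(1-Ce^{-cr})\,\omega\otimes\omega\le\omega\le(1+Ce^{-cr})\,\omega\otimes\omega$.

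e) The pressure $\mathcal P(\mu)=\lim|I|^{-1}\log\Tr e^{-\beta H_I+\mu M_I}$ is real
analytic, and $m=\mathcal P'(\mu)$.
\end{proposition}

Parts a) and e) are due to Araki \cite{Ara}, and b) follows at once from a). For c)
and d) see \cite{BCP}; the boundary fields are local perturbations, covered by a).
By b), the logarithm of the partition function is $|I|\mathcal P+O(1)$. Thus, for
intervals $J\subset I$,
\begin{equation}\label{expmom}
\Tr\rho_I(\pm\mu)\,e^{\lambda(M_J\mp m|J|)}\le Ce^{C\lambda^2|J|},\qquad|\lambda|\le1 .
\end{equation}

Next we introduce an auxiliary system, the {\em carrier}. Its Hilbert space is
$\calK=\ell^2(\{0,1,\dots\})$, and $\calN\ket k=k\ket k$. With
$r_k=\sqrt{1-q^{2k}}$, define $R$ on $\calK\otimes\mathbb C^2$ by
\begin{equation}\label{Rdef}
R\ket{k,\up}=q^k\ket{k,\up}+r_k\ket{k-1,\dn},\qquad
R\ket{k-1,\dn}=r_k\ket{k,\up}-q^k\ket{k-1,\dn}.
\end{equation}
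Then $R=R^*=R^{-1}$, and $R$ commutes with $S-\calN$. Let $R^\infty$, acting on
$\ell^2(\Z)\otimes\mathbb C^2$, exchange $\ket{k,\up}$ and $\ket{k-1,\dn}$. A carrier
far from zero simply flips the spin:
\begin{equation}\label{flip}
\|(R-R^\infty)\one_{\{\calN\ge k\}}\|\le2q^k,\qquad k\ge1 .
\end{equation}
The operator $R$ is a $q$-oscillator Lax matrix of the kind used in \cite{BS}. At
$q=0$, passing the carrier along the chain performs Pitman's transformation
\cite{Pit}. Its relation to $SU_q(2)$ is studied in \cite{CC}, and its use for the
box-ball system in \cite{CKST}.

We write $R_x$ when the spin is the one at $x$, and $W_{[x,y]}=R_y\cdots R_x$. Let
$\gamma=(1-e^{-\mu})e^{-\mu\calN}$.

\begin{lemma}\label{intertwine}
The unitary $W_I$ commutes with $M_I-\calN$, and
$W_IH^{+-}_{[x,x+1]}=H^{-+}_{[x,x+1]}W_I$ for every bond in $I$. Consequently
$W_IH^{+-}_I=H^{-+}_IW_I$, and
\begin{align}
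W_I\big(\rho^{+-}_I(\mu)\otimes\gamma\big)W_I^*&=\rho^{-+}_I(\mu)\otimes\gamma,
\label{stat1}\\
W_I\big(\rho^{+-}_I(-\mu)\otimes e^{\mu\calN}\big)W_I^*
&=\rho^{-+}_I(\mu)\,e^{\mu(\calN-2M_I)}.\label{stat2}
\end{align}
\end{lemma}

\begin{proof}
The operators $H^{+-}_{[1,2]}$ and $H^{-+}_{[1,2]}$ are the orthogonal projections
onto $\chi=q\ket{\up\dn}-\ket{\dn\up}$ and $\chi'=\ket{\up\dn}-q\ket{\dn\up}$. From
\eqref{Rdef},
\begin{align*}
R_2R_1\ket{k,\up\dn}&=q^kr_{k+1}\ket{k+1,\up\up}-q^{2k+1}\ket{k,\up\dn}
+r_k^2\ket{k,\dn\up}-q^kr_k\ket{k-1,\dn\dn},\\
R_2R_1\ket{k,\dn\up}&=q^{k+1}r_{k+1}\ket{k+1,\up\up}+r_{k+1}^2\ket{k,\up\dn}
-q^{2k+1}\ket{k,\dn\up}-q^{k+1}r_k\ket{k-1,\dn\dn}.
\end{align*}
Hence
\begin{equation}\label{singlet}
R_2R_1(\ket k\otimes\chi)=-\ket k\otimes\chi' ,
\end{equation}
which proves the relation for one bond. The kink and antikink Hamiltonians are sums
of their bond terms. Conjugating $\exp(-\beta H^{+-}_I\pm\mu(M_I-\calN))$ gives the
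last two formulae. The normalizations agree in \eqref{stat1} because the trace is
preserved, and in \eqref{stat2} by the spin flip.
\end{proof}

The next lemma says that negative magnetization drives the carrier away from zero,
whatever the interference between different configurations.

\begin{lemma}\label{escape}
Let $\phi$ be a unit vector on an interval $I$ with $M_I\phi=-v\phi$, $v>0$. Then for
every $k$,
$$
\|\one_{\{\calN\le v\}}W_I(\ket k\otimes\phi)\|^2\le Ce^{-cv}.
$$
\end{lemma}

\begin{proof}
The operator $O=\bra kW_I^*\one_{\{\calN\le v\}}W_I\ket k$ is nonnegative. It commutes
with $M_I$ and with every $H^{+-}_{[x,x+1]}$. Let $\lambda$ be its largest eigenvalue
in the given sector, with eigenvector $\phi$. If $H^{+-}_{[x,x+1]}\phi\ne0$, this
vector is also an eigenvector, and it has the factor $\chi$ on the bond. By
\eqref{singlet} we can delete that bond, and obtain an eigenvector on a shorter chain
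with the same $\lambda$ and $v$.

After repeating this, we may assume that $\phi$ is annihilated by every bond term.
It is then the kink ground state, with $d\ge2v$ down spins. Its amplitudes are
proportional to $q^{-\sum x_i}$, where the $x_i$ are the positions of the down spins.
So its squared overlap with $e=\ket{\up\dots\up\dn\dots\dn}$ is at least
$\prod_{i\ge1}(1-q^{2i})$, and $\lambda\le C\langle e,Oe\rangle$.

For the input $e$, the output spins record the path of the carrier, which is
therefore a Markov chain. At a down spin it stays at $i$ with probability $q^{2i+2}$
and otherwise moves to $i+1$. The number of stays during the last $d$ steps is bounded
by a sum of independent geometric variables with parameters $q^2,q^4,\dots$, and so
has an exponential tail. Ending in $\{\calN\le v\}$ requires at least $v$ stays.
\end{proof}

\section{Evaluation of $H^{++}_\Lambda$ on folded states}\label{sec:fold}

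Let $\Hil$ be the spin space of $\Lambda$. We use two carriers, and call
$\Hil\otimes\calK\otimes\calK$ the {\em physical} space. For a {\em cut} $x$ with
$-L\le x<L$, the first carrier travels from $-L$ to $x$ and the second from $L$ to
$x+1$:
$$
W_x=(R^{(1)}_x\cdots R^{(1)}_{-L})\,(R^{(2)}_{x+1}\cdots R^{(2)}_L).
$$
The {\em unfolded} space is $\Hil\otimes\ell^2(\Z^2)$. Its basis vectors consist of a
spin configuration and two {\em levels} $\ell=(\ell_-,\ell_+)$. The height of the
configuration is $Y(y)=2M_{[-L,y]}$, with $Y(-L-1)=0$, and we put $w=\ell_+-\ell_-$.
Let $J_x$ be the isometry which keeps the spins and replaces the carrier values
$k_1,k_2$ by
\begin{equation}\label{levels}
\ell_-=Y(x)-k_1,\qquad\ell_+=Y(x)+k_2 .
\end{equation}
Then $U_x=W_x^*J_x^*$ maps the subspace $\{\ell_-\le Y(x)\le\ell_+\}$ isometrically
onto the physical space. The physical Hamiltonian is $H^{++}=H^{++}_\Lambda$ and the
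unfolded one is $H^{--}=H^{--}_\Lambda$. They act on the spins only. Both spaces are
tensored with a purifying space on which no operator acts.

Let $K=C_0\log N$ and assume $n\ge C_2K$. The constants $C_0$ and $C_2$ will be taken
large, and the constants $C$ and $c$ in the estimates of this section do not depend
on them. A quantity is {\em negligible} if it is $O(N^Ce^{-cK})$, and we write
$\approx$ for equality up to a negligible error. A sum of polynomially many negligible
terms is negligible. We fix $C_0$ so large that all the negligible terms below tend
to zero.

\begin{definition}
An unfolded configuration is {\em good} if
$$
|Y(y')-Y(y)-2m(y'-y)|\le\sqrt{K(y'-y)}+K\quad\text{for all }y<y' .
$$
An unfolded vector is {\em tame} if its reduced density matrix on the spins is at most
$\Gamma\rho^{--}_\Lambda(\mu)$, with $\Gamma$ independent of $N$ and $n$, and it is
supported on levels with
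\begin{equation}\label{admissible}
|\ell_--2mL|\le4\sqrt{LK},\qquad|w-2mn|\le4\sqrt{nK}.
\end{equation}
\end{definition}

Tameness is preserved by $e^{-itH^{--}}$ and by fixing the value of $\ell$. By
Proposition \ref{Gibbs} a), it is preserved by each local term of $H^{--}$. It is also
preserved by any bounded function of a single height $Y(y)$. Indeed, such a function
commutes with the product state in Proposition \ref{Gibbs} b). So we may always split
a tame vector into polynomially many tame pieces, on each of which $\ell$ and the
heights at a bounded number of sites are fixed.

Let $\mathcal G$ project onto the good configurations. By \eqref{expmom},
$\mathcal G\phi\approx\phi$ for tame $\phi$. In particular, a piece whose fixed heights
occur in no good configuration is negligible.

There is a constant $C_1=C_1(m)\ge3$ such that good configurations satisfy
\begin{equation}\label{back}
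Y(y')\ge Y(y)-(C_1-2)K\quad\text{for }y\le y' .
\end{equation}
Call the cut $x$ {\em valid} if $\ell_-+C_1K\le Y(x)\le\ell_+-C_1K$, and let $E_x$ be the
corresponding projection. For a level $v\in[\ell_-,\ell_+]$ define the crossing operators
$$
\pi^v_x=\one_{\{Y(x)\ge v\}}-\one_{\{Y(x-1)\ge v\}} .
$$
They vanish unless $|Y(x)-v|\le1$. On good configurations with \eqref{admissible} they
satisfy $\sum_{x<L}\pi^v_x=1$. With $\bar\ell=(\ell_-+\ell_+)/2$, the {\em folding map} is
$$
U=\sum_{-L\le x<L}U_x\,\pi_x^{\bar\ell}.
$$
It places the cut in the middle of the droplet, wherever the droplet may be.

\begin{proposition}\label{dynamics}
Let $\phi$ be tame. Then

a) $UE_x\phi\approx U_xE_x\phi$ for every $x$.

b) $e^{-itH^{++}}U\phi\approx Ue^{-itH^{--}}\phi$ for $|t|\le L$.
\end{proposition}

\begin{proof}
We have $W_{x+1}=R^{(1)}_{x+1}R^{(2)}_{x+1}W_x$. Suppose both factors $R$ are replaced by
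$R^\infty$, and the spin at $x+1$ is $s/2$. Then this spin is unchanged, and $(k_1,k_2)$
becomes $(k_1+s,k_2-s)$. Since $Y(x+1)=Y(x)+s$, the levels \eqref{levels} do not change. By
\eqref{flip}, $U_{x+1}-U_x$ therefore has norm at most $Cq^K$ on the subspace
$\{\ell_-+K\le Y(x)\le\ell_+-K\}$. By \eqref{back}, this condition holds at every site
between two valid cuts of a good configuration. Hence
$$
\|(U_{x'}-U_x)E_xE_{x'}\mathcal G\|\le CLq^K .
$$
As $\pi^{\bar\ell}_{x'}$ is supported on valid cuts, summing over $x'$ gives a).

For b) we use the decompositions
$$
H^{++}=H^{+-}_{[-L,x]}+H^{++}_{[x,x+1]}+H^{-+}_{[x+1,L]},\qquad
H^{--}=H^{-+}_{[-L,x]}+H^{--}_{[x,x+1]}+H^{+-}_{[x+1,L]} .
$$
The outer terms conserve $Y(x)$. By Lemma \ref{intertwine} and its mirror image, they are
intertwined exactly by $U_x$. The middle term is affected only by
$R^{(1)}_xR^{(2)}_{x+1}$. If these are replaced by $R^\infty$, it becomes
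$H^{--}_{[x,x+1]}$, except that a hop which changes $Y(x)$ by $\pm2$ also changes
$(k_1,k_2)$ by $(\pm2,\mp2)$. Again the levels are unchanged. Thus
$\|(H^{++}U_x-U_xH^{--})E_x\|\le Cq^K$. Using this and a),
$$
H^{++}U\phi\approx\sum_xU_xH^{--}\pi^{\bar\ell}_x\phi
\approx\sum_xUH^{--}\pi^{\bar\ell}_x\phi\approx UH^{--}\phi .
$$
Apply this to the tame vectors $e^{-isH^{--}}\phi$ and integrate over $s$.
\end{proof}

We now show that $U$ does fold the height. On the physical space let
$G(y)=2M_{[-L,y]}-2\calN_1$, where $\calN_1$ refers to the first carrier. Define
$$
F_\ell(v)=v-2\min\{(v-\ell_-)_+,\,w\}.
$$

\begin{lemma}\label{height}
Let $\phi$ be tame, with fixed $\ell$ and $Y(y)=v$. Up to a negligible vector, $U\phi$ is
supported on $\{|G(y)-F_\ell(v)|\le CK\}$.
\end{lemma}

\begin{proof}
If $y$ is a valid cut, then $U\phi\approx U_y\phi$. Conservation of $M-\calN$ gives
$G(y)=v-2(v-\ell_-)=F_\ell(v)$ on this vector.

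Suppose $v<\ell_-+C_1K$, and insert the crossing operators of the level $\ell_-+2C_1K$. By
\eqref{back}, only crossings at sites $z>y$ contribute, and these are valid cuts. It thus
suffices to consider $U_z\phi'$, where $\phi'$ is tame with fixed $\ell$, $Y(y)=v$ and
$Y(z)$.

In $J_z^*\phi'$ the first carrier has a definite value $k\le2C_1K+1$. Its joint state with
the spins in $(y,z]$ is therefore at most
$Ce^{\mu k}\rho^{-+}_{(y,z]}(\mu)\otimes\gamma$. By \eqref{stat1}, after $W_{(y,z]}^*$ is
applied, the value $k'$ of this carrier exceeds $k+K$ with probability at most
$Ce^{-\mu K}$. The remaining factors of $W_z^*$ turn $Y(y)-2k'=v-2k'$ into $G(y)$. Since
$|F_\ell(v)-v|\le2C_1K$, the claim follows.

If $v>\ell_+-C_1K$, the same argument applies to the second carrier, with a cut $z<y$. The
conservation laws now give $G(y)=v-2w+2k'$.
\end{proof}

On the unfolded space, put $Z=M_{[-L,0]}-\ell_-/2$.

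\begin{proposition}\label{shape}
Let $\phi$ and $\phi'$ be tame.

a) Up to a negligible vector, $U\phi$ is supported on configurations that satisfy the
bounds of Theorem \ref{main} a).

b) $\langle U\phi,U\phi'\rangle\approx\langle\phi,\phi'\rangle$.

c) For fixed $\kappa$, $\|e^{i\kappa X_-/N}U\phi-Ue^{-i\kappa Z/(mN)}\phi\|\to0$.
\end{proposition}

\begin{proof}
a) Split $\phi$ into the pieces $\pi^{\ell_-}_z\pi^{\ell_+}_{z'}\phi$. Goodness and
\eqref{admissible} force $|z'-z-n|\le C\sqrt{nK}$. Let $\varepsilon'_x=-1$ on
$I_0=(z,z']$ and $\varepsilon'_x=1$ elsewhere. For an interval $I=(y,y']$, fix also $Y(y)$
and $Y(y')$, and apply Lemma \ref{height} at $y$ and at $y'$. By \eqref{back}, up to $O(K)$,
the function $F_\ell\circ Y$ equals $Y$ to the left of $z$, $2\ell_--Y$ between $z$ and
$z'$, and $Y-2w$ to the right of $z'$. It follows that the image of the piece is supported,
up to a negligible vector, where
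\begin{equation}\label{profile}
\Big|\sum_{x\in I}(S_x-m\varepsilon'_x)\Big|\le C(\sqrt{K|I|}+K).
\end{equation}
A union bound gives this for all $I$ at once. Now \eqref{profile} implies
$M_I-M_{I_0}\ge\frac m2|I\triangle I_0|-CK$. Since $|I_0|\ge n/2$ and $C_2$ is large, the
minimizing interval satisfies
\begin{equation}\label{walls}
|X_--z|+|X_+-z'|\le CK .
\end{equation}
This proves a).

b) Let $\Pi_x$ be the physical projection onto $\{X_-+n/4\le x\le X_+-n/4\}$. Consider a
good configuration with crossings $z,z'$ as above. If $|Y(x)-\bar\ell|\le1$, then $x$ is
within $C\sqrt{nK}$ of $(z+z')/2$. If $x$ is not valid, then $x\le z+CK$ or $x\ge z'-CK$.
So \eqref{walls} gives
$$
\Pi_xU\pi^{\bar\ell}_x\phi\approx U\pi^{\bar\ell}_x\phi,\qquad\Pi_xU(1-E_x)\phi'\approx0 .
$$
Together with Proposition \ref{dynamics} a), these yield
$$
\langle U\pi^{\bar\ell}_x\phi,U\phi'\rangle\approx
\langle U_x\pi^{\bar\ell}_x\phi,U_xE_x\phi'\rangle=\langle\pi^{\bar\ell}_x\phi,\phi'\rangle .
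$$
Now sum over $x$.

c) On good configurations $|Z|\le C\sqrt{LK}$, by \eqref{admissible}. Every crossing $z$ of
$\ell_-$ therefore satisfies $|z+Z/m|\le C(\sqrt{K|z|}+K)\le N^{4/5}$. Divide the range of
$-Z/m$ into bins of width $N^{4/5}$ with centers $x_i$, and write $\phi=\sum_i\phi_i$
accordingly. By \eqref{walls}, $U\phi_i$ is supported on $\{|X_--x_i|\le2N^{4/5}\}$, up to a
negligible vector. These sets have bounded overlap. Using b), both vectors in c) are then
within $O(N^{-1/5})$ of $\sum_ie^{i\kappa x_i/N}U\phi_i$.
\end{proof}

\section{Existence of Gaussian fluctuations in the pure phase}\label{sec:fluct}

In this section we work on the infinite chain, in the GNS space of $\omega$. We identify an
observable $O$ with its vector, so that $\|O\|_\omega^2=\omega(O^*O)$. Let $\delta$ be the
generator of $\alpha_t$. Our aim is to replace the time-evolved height by a sum of local
observables at time zero. This is a form of linearized Euler hydrodynamics, which is studied
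for general spin chains in \cite{Doy}. We give a direct proof of the version we need.

Let $P_y$ be the orthogonal projection onto the closure of $\Alg_{\le y}$, and let
$D_y=P_y-P_{y-1}$ and $\hh=\ran D_0$. For a local observable $O$, Proposition \ref{Gibbs} d)
gives $\|P_{-r}(O-\omega(O))\|_\omega\le Ce^{-cr}$. Hence the transform
$$
\hat O(p)=\sum_ye^{-ipy}\,\tau_{-y}D_yO
$$
is a unitary map from the orthogonal complement of the constants onto
$L^2([-\pi,\pi],dp/2\pi;\hh)$. It turns $\tau_x$ into multiplication by $e^{-ipx}$. If $O$ is
exponentially localized in norm, then $\hat O(p)$ is smooth, and we write $[O]=\hat O(0)$. For
two such observables,
\begin{equation}\label{hydro}
\langle[O],[O']\rangle=\sum_x\big(\omega(O^*\tau_xO')-\omega(O^*)\omega(O')\big).
\end{equation}
The next lemma is proved in Appendix A.

\begin{lemma}\label{fiber}
a) The transform turns $\delta$ into a family of skew-adjoint operators
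$\delta(p)=\delta_0+e^{-ip}\mathsf B-e^{ip}\mathsf B^*$, where $\mathsf B$ is bounded.

b) The vectors $[O]$, with $O$ local, are dense in $\hh$.
\end{lemma}

Let $\mathbb P$ project onto $\ker\delta(0)$. Define the bounded self-adjoint operator
$$
\sfA=-i\,\mathbb P\,\delta'(0)\,\mathbb P .
$$
Suppose $\delta O=\tau_{-1}O'-O'$, with $O$ and $O'$ exponentially localized. Then
$\delta(p)\hat O(p)=(e^{ip}-1)\hat O'(p)$. Letting $p\to0$, we obtain
\begin{equation}\label{current}
\mathbb P[O]=[O],\qquad\sfA[O]=\mathbb P[O'] .
\end{equation}
This applies to $O=S_0$ and $O'=j_0$. We put $\xi=[S_0]$ and
\begin{equation}\label{Ddef}
D=\frac{\langle\xi,|\sfA|\xi\rangle}{2m^2}.
\end{equation}
This is finite, and Appendix B shows that $\sfA\xi\neq0$, so that $D>0$.

For a finite sum $\Psi=\sum_iu_i\otimes O_i$, with compactly supported functions $u_i$ and
local observables $O_i$, define the field
$$
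\Phi_t(\Psi)=t^{-1/2}\sum_i\sum_yu_i(y/t)\big(\tau_yO_i-\omega(O_i)\big).
$$
We regard $\Psi$ also as the element $y\mapsto\sum_iu_i(y)[O_i]$ of $L^2(\R;\hh)$. We call
$\Psi$ {\em simple} if the $u_i$ are real and smooth, and the $O_i$ are self-adjoint and conserve
the magnetization. For an integer $\theta\ge1$, let $u_\theta(y)=(1+y/\theta)_+$ for $y\le0$ and
$u_\theta(y)=0$ for $y>0$.

\begin{proposition}\label{Euler}
a) For every $T\ge0$ and $\epsilon>0$ there is a simple $\Psi$ with
$$
\lim_{t\to\infty}\|\alpha_{tT}\Phi_t(u_\theta\otimes S_0)-\Phi_t(\Psi)\|_\omega
=\|u_\theta(\cdot+T\sfA)\xi-\Psi\|\le\epsilon .
$$

b) For simple $\Psi_1,\dots,\Psi_k$,
$$
\lim_{t\to\infty}\omega\big(e^{i\Phi_t(\Psi_1)}\cdots e^{i\Phi_t(\Psi_k)}\big)
=\exp\Big(-\tfrac12\sum_i\|\Psi_i\|^2-\sum_{i<l}\langle\Psi_i,\Psi_l\rangle\Big).
$$
\end{proposition}

\begin{proof}
a) We first claim that $e^{t\delta(\kappa/t)}\zeta\to e^{i\kappa\sfA}\zeta$ for
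$\zeta\in\ker\delta(0)$. By Duhamel's formula, the difference equals
$$
\kappa\int_0^1e^{st\delta(\kappa/t)}(1-\mathbb P)\delta'(0)\,e^{i(1-s)\kappa\sfA}\zeta\,ds+O(1/t).
$$
The vector on which the exponential acts is continuous in $s$ and lies in the closure of
$\ran\delta(0)$. Approximate it uniformly by a step function with values of the form
$\delta(0)\zeta'=\delta(\kappa/t)\zeta'+O(1/t)$. Each step then contributes $O(1/t)$ to the
integral, which proves the claim.

Now take transforms of the two fields and substitute $p=\kappa/t$. By the claim and Plancherel's
theorem, the equality in a) holds for every $\Psi$ with smooth $u_i$. By Lemma \ref{fiber} b), its
right side can be made arbitrarily small.

It remains to make $\Psi$ simple. Write $O_t=\alpha_{tT}\Phi_t(u_\theta\otimes S_0)$. We may take
the $u_i$ real, and averaging over rotations about the $3$-axis does not increase the error. For a
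rotation-invariant $O$, let $\bar O=\int g(s)\alpha_s(O)\,ds$, with $g$ the standard Gaussian
density. The KMS condition and the spectral theorem give $\|\bar O^*\|_\omega\le C\|O\|_\omega$.
Also $\|\bar O_t-O_t\|=O(t^{-1/2})$, by the continuity equation. As $O_t$ is self-adjoint, replacing
each $O_i$ by the self-adjoint part of $\bar O_i$ multiplies the limiting error by at most a constant.
These new observables are exponentially localized, and we truncate them by partial traces.

b) This is the noncommutative central limit theorem \cite{GVV,Mat}. To obtain it with test functions,
divide the support into $O(t^{2/5})$ blocks of length $t^{3/5}$, separated by gaps of length
$(\log t)^2$. The terms that meet a gap have total operator norm $o(1)$. By Proposition \ref{Gibbs} d),
the expectation factorizes over the blocks up to $o(1)$, and a product of three fields of one block has
$\omega$-norm $O(t^{-3/5})$. In each block, expand the exponentials to total order two, starting from the
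right. The errors add up to $O(t^{-1/5})$, and the quadratic terms give the stated limit.
\end{proof}

Put $\Psi^\theta_T=u_\theta(\cdot+T\sfA)\xi$. By the spectral theorem, the inner products of these vectors
are real, and
\begin{equation}\label{cov}
\lim_{\theta\to\infty}\langle\Psi^\theta_T-\Psi^\theta_0,\Psi^\theta_{T'}-\Psi^\theta_0\rangle
=2m^2D\min(T,T').
\end{equation}
Indeed, for a spectral value $v$ only the jump of $u_\theta$ contributes in the limit, and it contributes
$|v|\min(T,T')$.

The observable $\Xi=\sqrt t\,\Phi_t(u_\theta\otimes S_0)$ satisfies, for integer $t$,
\begin{equation}\label{taper}
\delta\Xi=\bar\jmath-j_0,\qquad\bar\jmath=\frac1{\theta t}\sum_{-\theta t\le y<0}j_y,\qquad
\|\bar\jmath\|_\omega\le C(\theta t)^{-1/2}.
\end{equation}
The last bound holds because $\omega(j_0)=0$ by reflection symmetry. Thus
$Q_t=\Xi-\alpha_t(\Xi)+O(\sqrt{t/\theta})$ in $\omega$-norm, and \eqref{Dformula} follows from
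Proposition \ref{Euler} a) and \eqref{cov}.

\section{Remainder of the proof}\label{sec:ROP}

Let $\Omega$ be a purification of $\rho_n\otimes\gamma\otimes\gamma$. Put $x_0=\lfloor n/2\rfloor$ and
$\psi=J_{x_0}W_{x_0}\Omega$, so that $\Omega=U_{x_0}\psi$. Let $J$ be the set of sites of $[-3L/4,3L/4]$ at
distance more than $\sqrt N$ from $0$, $x_0$ and $n$. It consists of at most four intervals.

\begin{lemma}\label{unfold}
a) For every $\epsilon>0$ there is a tame vector $\phi$, on which $Z$ is bounded independently of $N$, such
that $\|\psi-\phi\|\le\epsilon$ and $\|\Omega-U\phi\|\le\epsilon$ for large $N$.

b) Let $O$ be a contraction supported in $J$ which conserves the magnetization of each interval of $J$. Then
$\langle\psi,O\psi\rangle-\omega(O)\to0$, uniformly in $O$.
\end{lemma}

\begin{proof}
We describe the first carrier; the second is its mirror image. After it has passed $[-L,0]$, it is
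independent of the spins of the droplet. By Proposition \ref{Gibbs} b) and \eqref{stat1}, its state is at most
$C\gamma$.

Let $r\le x_0$. By \eqref{expmom}, outside an event of probability $Ce^{-cr}$ we have $M_{[1,r]}\le-mr/2$ and
$$
2M_{(r,y]}\le mr/4-m(y-r)\quad\text{for all }y\in(r,x_0].
$$
By Lemma \ref{escape}, the carrier exceeds $mr/2$ after passing $r$, with probability at least $1-Ce^{-cr}$.
(Different values of $M_{[1,r]}$ do not interfere, because $M-\calN$ is conserved.) If all the later factors
were $R^\infty$, the carrier would then exceed $mr/4+m(y-r)$ at $y$. Summing \eqref{flip} over $y$, we conclude:
\begin{equation}\label{replace}
\text{replacing $R_y$ by $R_y^\infty$ for all $y\in(r,x_0]$ changes $\psi$ by at most $Ce^{-cr}$.}
\end{equation}

a) Let $\nu_-=Y(0)-\ell_-=2Z$ and $\nu_+=\ell_+-Y(n)$. The quantity $\nu_-$ is the value of $\calN-2M_{[1,y]}$
after the carrier has passed $y=x_0$. Advancing $y$ with $R^\infty$ does not change this value. The carrier moves
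by at most one at each site, so \eqref{replace} gives $|\nu_-|\le3r$ with probability at least $1-Ce^{-cr}$. Fix
$r$ large and project $\psi$ onto $\{|\nu_\pm|\le3r\}$. Call the result $\phi_0$.

By Proposition \ref{Gibbs} b),
$$
\rho_n\le C\rho^{+-}_{[-L,0]}(\mu)\otimes\rho^{+-}_{[1,x_0]}(-\mu)\otimes
\rho^{-+}_{(x_0,n]}(-\mu)\otimes\rho^{-+}_{(n,L]}(\mu).
$$
Apply \eqref{stat1} on the outer intervals, use $\gamma\le e^{\mu\calN}$, and apply \eqref{stat2} on the inner
intervals. The unfolded state is then bounded by $Ce^{\mu(\nu_-+\nu_+)}$ times a product of four Gibbs states,
all with field $+\mu$. This product commutes with $\nu_\pm$. Hence the spin marginal of $\phi_0$ is at most
$Cr^2e^{6\mu r}\rho^{--}_\Lambda(\mu)$.

On good configurations, $|\nu_\pm|\le3r$ implies \eqref{admissible}, and also implies that the cut $x_0$ is valid.
So the projection $\phi$ of $\phi_0$ onto the levels \eqref{admissible} is tame and satisfies $\phi\approx\phi_0$.
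By Proposition \ref{dynamics} a), $U\phi\approx U_{x_0}\phi$. This proves a).

b) Since $O$ commutes with $Y(x_0)$, the map $J_{x_0}$ can be omitted. If $J$ has intervals inside the droplet, we
use \eqref{replace} with $r=\lfloor\sqrt N\rfloor$. The factors $R^\infty$ then just flip the spins in $O$, because
$O$ conserves the magnetization of each interval. These spins are therefore distributed as in
$\rho^{00}_{[1,n]}(\mu)$.

The unfolded spins to the left of $-\sqrt N$ depend only on the physical spins there and on the first carrier. By
Proposition \ref{Gibbs} c), we may replace $\rho^{+0}_{[-L,0]}(\mu)$ by $\rho^{+-}_{[-L,0]}(\mu)$ for these spins.
By \eqref{stat1}, its image is $\rho^{-+}_{[-L,0]}(\mu)$. The right side is treated in the same way.

The three parts are independent, and on $J$ each is within $o(1)$ of $\omega$ by Proposition \ref{Gibbs} c). Finally,
$\omega$ factorizes over them up to $o(1)$ by Proposition \ref{Gibbs} d).
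\end{proof}

Part a) of Theorem \ref{main} now follows. With $\phi$ as in the lemma, $e^{-itH^{++}}\Omega$ is within
$\epsilon+o(1)$ of $Ue^{-itH^{--}}\phi$. Proposition \ref{shape} a) applies to this vector, and $\epsilon$ is
arbitrary.

For part b), put $t=N^2$ and $t_i=tT_i$, and first take $f_i(x)=e^{i\kappa_ix}$. On the unfolded space, $O(s)$
denotes evolution by $H^{--}$. Let $\lambda_i=-\kappa_i/(mN)$. We apply Propositions \ref{dynamics} b) and
\ref{shape} c) to one factor at a time, from right to left. All the intermediate vectors are tame. Proposition
\ref{shape} b) then gives
\begin{equation}\label{reduce}
\Big\langle\Omega,\prod_ie^{i\kappa_iX_-(t_i)/N}\,\Omega\Big\rangle
=\Big\langle\phi,\prod_ie^{i\lambda_iZ(t_i)}\phi\Big\rangle+O(\epsilon)+o(1).
\end{equation}

Write $Z=\Xi+\Theta$, with $\Xi$ as in \eqref{taper}. At equal times $\Xi$ and $\Theta$ commute, and
$i[H^{--},\Theta]=-\bar\jmath$. If $O$ is $\Xi$ or $\Theta$, then $i[H^{--},O]$ is a combination of currents whose
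coefficients have bounded absolute sum. By Proposition \ref{Gibbs} a), conjugating $O$ by
$\rho^{--}_\Lambda(\mu)^{1/2}$ changes it by a bounded operator. It follows that $e^{i\lambda O(s)}$ preserves
tameness for $|\lambda|\le1$.

We will use the inequality
\begin{equation}\label{Duh}
\|(e^{iO}-e^{iO'})\phi'\|\le\sup_{0\le s\le1}\|(O-O')e^{isO}\phi'\| ,
\end{equation}
valid for self-adjoint $O$ and $O'$. On tame vectors, norms are bounded by a constant times the norms in
$\rho^{--}_\Lambda(\mu)$. For the observables that occur below, the latter differ from the $\omega$-norms by $o(1)$.
This follows from Proposition \ref{Gibbs} c) and the Lieb--Robinson bound \cite{LR}, since all distances and times are
$O(N^2)$ while $L=N^3$.

By \eqref{taper} and \eqref{Duh}, changing the time argument of $e^{i\lambda\Theta(t_i)}$ by $O(t)$, with
$\lambda=O(1/N)$, changes its action on a tame vector by $O(\theta^{-1/2})$. Starting at the left of the product, we
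move each such factor to the time of the next factor. It then commutes with that factor, and we merge it with the next
$\Theta$. At the end we move it to time zero. With $\lambda=\sum_i\lambda_i$, this gives
$$
\prod_ie^{i\lambda_iZ(t_i)}\phi=\prod_ie^{i\lambda_i\Xi(t_i)}\;e^{-i\lambda\Xi}\,e^{i\lambda Z}\phi+O(\theta^{-1/2}).
$$
Since $Z$ is bounded on $\phi$, we have $e^{i\lambda Z}\phi=\phi+o(1)$.

Next we replace each $\Xi(t_i)/N$, and $\Xi/N$, by a simple field from Proposition \ref{Euler} a). We again work from
left to right, so that the error in \eqref{Duh} is always evaluated on a tame vector. The terms of these fields that
are not supported in $J$ have total norm $O(N^{-1/2})$, and can be dropped. We now replace $\phi$ by $\psi$, at a cost
$O(\epsilon)$, and then $\psi$ by $\omega$, using Lemma \ref{unfold} b). Proposition \ref{Euler} b) gives the limit.

Letting the accuracy of the simple fields tend to zero, we find that all limit points of \eqref{reduce} lie within
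$O(\epsilon)+O(\theta^{-1/2})$ of
$$
\exp\Big(-\frac1{2m^2}\Big\|\sum_i\kappa_i(\Psi^\theta_{T_i}-\Psi^\theta_0)\Big\|^2\Big).
$$
The constant in the second error depends on $\epsilon$. So we let $\theta\to\infty$ and then $\epsilon\to0$. By
\eqref{cov}, the limit is $\exp(-D\sum_{i,l}\kappa_i\kappa_l\min(T_i,T_l))$. This proves b) for trigonometric polynomials.

In particular, the spectral measure of $X_-(t_i)/N$ converges, and hence is tight, in any vector obtained from $\Omega$
by applying such polynomials. We can therefore approximate $f_k$, then $f_{k-1}$, and so on, by uniformly bounded
trigonometric polynomials, with an arbitrarily small error in norm. This completes the proof of Theorem \ref{main}.
\hfill$\square$

\section{Results for the Infinite Chain}\label{sec:inf}

To prove Theorem \ref{main2}, take $n=\lfloor L/2\rfloor$. The observable in that theorem is bounded uniformly in $N$. By
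the Lieb--Robinson bound, it differs by $o(1)$ in norm from its counterpart for $H^{++}_\Lambda$, and from an observable
supported in $[-L/4,L/4]$. On this interval $\rho_n$ and $\omega_{+-}$ differ by $o(1)$, by Proposition \ref{Gibbs} c). We
may therefore compute the limiting distribution in the finite chain.

For smooth $f$, Theorem \ref{main} a) and summation by parts show that $N^{-1}\sum_xf(x/N)(S_x-m\varepsilon_x)\to0$ in
probability at time $N^2T$. Uniform approximation extends this to continuous $f$. With probability tending to one,
$X_+\ge L/4$, so that $\varepsilon_x=\operatorname{sgn}(X_--x+\frac12)$ on the support of the sum. Theorem \ref{main} b)
now gives the stated limit. Taking its expectation gives the error function.\hfill$\square$

\section*{Appendix A}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we prove Lemma \ref{fiber}.

a) The map $\mathrm{ad}_y:O\mapsto i[h_y,O]$ is bounded in $\omega$-norm, because $h_y\rho_Ih_y\le C\rho_I$ by Proposition
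\ref{Gibbs} a). The operator $\delta-\mathrm{ad}_y$ generates the dynamics with the bond $(y,y+1)$ removed, which leaves
$\ran P_y$ invariant. Put $\mathsf B_y=(1-P_y)\,\mathrm{ad}_yP_y$. Then $\mathrm{ad}_y-\mathsf B_y+\mathsf B_y^*$ is bounded
and maps $\ran P_y$ into itself. By the Dyson series, the unitary group generated by $\delta-\mathsf B_y+\mathsf B_y^*$ leaves
$\ran P_y$ invariant, and so it commutes with $P_y$.

Thus $P_y$ preserves the domain of $\delta$, and
$$
[\delta,P_y]=\mathsf B_y+\mathsf B_y^*,\qquad\mathsf B_y=(1-P_y)\delta P_y .
$$
As $\mathrm{ad}_y$ maps $\Alg_{\le y}$ into $\Alg_{\le y+1}$, we have $\mathsf B_y=D_{y+1}\mathsf B_y$. Consequently
$\mathsf B_yP_{y-1}=(1-P_y)\mathsf B_{y-1}=0$, so $\mathsf B_y=D_{y+1}\mathsf B_yD_y$. Therefore $\sum_y\mathsf B_y$ is bounded,
and $\delta-\sum_y(\mathsf B_y-\mathsf B_y^*)$ commutes with every $D_y$ and with translations. This is a), with
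$\mathsf B=\tau_{-1}\mathsf B_0$.

b) The vectors $D_0O=O-P_{-1}O$, with $O\in\Alg_{\le0}$ local, are dense in $\hh$. The transform of such a vector is constant and
equal to the vector itself. It suffices to show that $P_{-1}O$ is a rapidly localized observable. Its local truncations then
approximate it in every $D_y$, summably in $y$.

Consider a finite interval with Gibbs state $\rho$. Let $\rho_l$ and $\rho_r$ be the Gibbs states of the parts $x\le-1$ and
$x\ge0$, and let $\rho_0=\rho_l\otimes\rho_r$. Write $\Tr_r$ for the trace over the right part. The definition of an orthogonal
projection gives
\begin{equation}
P_{-1}O=\Tr_r(O\rho)\,(\Tr_r\rho)^{-1}=\mathcal X_O\,\mathcal X_1^{-1},\qquad
\mathcal X_O=\Tr_r\big(O\rho\rho_0^{-1}\rho_r\big).
\end{equation}
By Proposition \ref{Gibbs} a), $\mathcal X_O$ is rapidly localized. Moreover,
$\mathcal X_1=\rho_l^{1/2}\mathcal Y\rho_l^{-1/2}$, where $\mathcal Y=\Tr_r(\rho_r\,\rho_0^{-1/2}\rho\rho_0^{-1/2})$. The operator
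$\mathcal Y$ is rapidly localized, and $\mathcal Y\ge c$ by Proposition \ref{Gibbs} b). Hence $\mathcal Y^{-1}$ is rapidly localized,
and so is $\mathcal X_1^{-1}$. These bounds are uniform in the interval, and the operators converge as it increases to $\Z$. This
proves b).

\section*{Appendix B}
\setcounter{equation}{0}
\renewcommand{\theequation}{B.\arabic{equation}}

We show that $\sfA\xi\ne0$. Suppose, to the contrary, that $\sfA\xi=0$. Let $O$ be a conserved density with current $O'$, where $O'$
conserves the magnetization. Then \eqref{hydro} and \eqref{current} give
\begin{equation}\label{zero}
\langle[O],[j_0]\rangle=0,\qquad\partial_\mu\,\omega(O')=\langle\xi,[O']\rangle=\langle\sfA\xi,[O]\rangle=0 .
\end{equation}

For $\beta=0$ we use the energy current $O=i[h_{-1},h_0]$, which is a conserved density, as in \cite{ZNP}. It equals
$-S_{-1}j_0-j_{-1}S_1$ plus a term that exchanges the spins at $\pm1$. In the product state this gives
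$\langle[O],[j_0]\rangle=-2m\,\omega(j_0^2)\ne0$, a contradiction.

Now let $\beta>0$. We will show that \eqref{zero} forces $m$ to be the magnetization of a free spin. Write $\Delta=\cosh\eta$, and
introduce an extra spin $\frac12$, labelled $*$. Let $\calR_x(u)$ be the six-vertex matrix acting on the spins $*$ and $x$. It is the
identity on $\ket{\up\up}$ and $\ket{\dn\dn}$, and on the span of $\ket{\up\dn}$ and $\ket{\dn\up}$ it is
$$
\frac1{\sinh(\eta+iu)}\begin{pmatrix}\sinh iu&\sinh\eta\\ \sinh\eta&\sinh iu\end{pmatrix}.
$$
It is unitary for real $u$, and $\calR_x(0)$ exchanges the two spins. With a prime denoting $\partial_u$, it satisfies Sutherland's
identity \cite{Sut}
$$
[h_x,\calR_{x+1}\calR_x]=iA\,(\calR_{x+1}\calR_x'-\calR_{x+1}'\calR_x).
$$
Put $k_x=-i\calR_x^{-1}\calR_x'$. The identity says that
$$
g_x:=\calR_{x+1}^{-1}h_x\calR_{x+1}-Ak_{x+1}=\calR_x(h_x-Ak_x)\calR_x^{-1}.
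$$
Let $H^{(x)}(u)$ be the Hamiltonian in which $h_x$ is replaced by $g_x$. Then $\calR_xH^{(x-1)}=H^{(x)}\calR_x$. Differentiating in $u$
gives
\begin{equation}\label{lax}
i[H^{(x-1)},k_x]=g'_{x-1}-\calR_x^{-1}g_x'\calR_x .
\end{equation}

For small real $u$ and a local operator $O$, let $\Lambda_x(O)$ be the limit, as $y\to-\infty$, of
$(\calR_x\cdots\calR_y)^*O(\calR_x\cdots\calR_y)$. Each $\calR$ is within $O(u)$ of the exchange. So each new site multiplies the part of
the operator that acts nontrivially on $*$ by a factor $O(u)$ in norm. The limit is therefore an exponentially localized observable of the
chain alone, and $\delta\Lambda_x(O)=\Lambda_x(i[H^{(x)},O])$.

By \eqref{lax}, $\Lambda_{-1}(k_0)$ is a conserved density with current $\Lambda_0(g_0')$. It is one of the quasilocal charges of
\cite{IMPZ}. The product of the $\calR$'s maps the Gibbs state of $H^{(y-1)}$ to that of $H^{(0)}$. Letting $y\to-\infty$, we obtain
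\begin{equation}
\omega(\Lambda_0(g_0'))=-\beta^{-1}\partial_u\log\mathcal Z,\qquad
\mathcal Z(u,\mu)=\lim_{I\uparrow\Z}\frac{\Tr e^{-\beta H_I^{(0)}(u)+\mu(M_I+S_*)}}{\Tr e^{-\beta H_I+\mu M_I}} .
\end{equation}
By \eqref{zero}, at our value of $\mu$ the ratio $\partial_\mu\mathcal Z/\mathcal Z$ is constant for small real $u$.

The operator $g_0$ is a rational function of $z=e^{iu}$. By Proposition \ref{Gibbs} a), $\mathcal Z$ is the expectation, under $\omega$ and
$\Tr(e^{\mu S_*}\,\cdot\,)$, of a rapidly localized operator which is analytic in $z$ and independent of $\mu$. Hence $\mathcal Z$ and
$\partial_\mu\mathcal Z$ are analytic on the $z$-sphere with finitely many points removed, and their ratio is the same at $z=1$ and at
$z=\infty$. We evaluate it at these two points.

At $z=1$, the operator $g_0$ is the sum of the two bond terms joining $*$ to the sites $0$ and $1$. The chain has one more site, so
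$\mathcal Z=e^{\mathcal P(\mu)}$ and the ratio is $m$. At $z=\infty$ we have $k_x=0$, and $\calR_x$ is a multiple of $e^{2\eta S_*S_x}$. Then
$H^{(0)}$ is conjugate to $H$ by $\exp(2\eta S_*\sum_{x\ge1}S_x)$, so $\mathcal Z=2\cosh(\mu/2)$. We conclude that
\begin{equation}\label{free}
m=\tfrac12\tanh(\mu/2).
\end{equation}

This is false for a ferromagnet, as the Poisson representation of \cite{Tot,AN} shows. Write
$$
h_x=\tfrac1{2\Delta}(1-\mathsf T_x)+\tfrac12(1-\Delta^{-1})(1-\mathsf E_x),
$$
where $\mathsf T_x$ exchanges the spins at $x$ and $x+1$, and $\mathsf E_x$ projects onto equal spins. Then $e^{-\beta H}$ is the average of a
time-ordered product of these operators, placed at the points of Poisson processes on $[0,\beta]$. Each realization divides the sites into
clusters $\mathcal C$ on which the spins must agree. In the trace it has weight $\prod_{\mathcal C}2\cosh(\mu|\mathcal C|/2)$. Under the weighted
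measure,
$$
m=\lim_{I\uparrow\Z}\tfrac12\,\mathbb E\tanh(\mu|\mathcal C_0|/2),
$$
where $\mathcal C_0$ is the cluster of the origin.

Adding one point changes the weight by a factor between $\frac12$ and $2$. So, with probability bounded below uniformly in $I$, the bond $(0,1)$
carries a single $\mathsf E$ and there is no other point on it or on the two adjacent bonds. On this event $|\mathcal C_0|\ge2$. Hence
$m>\frac12\tanh(\mu/2)$, contradicting \eqref{free}. Therefore $\sfA\xi\ne0$ and $D>0$.

\end{document}
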